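\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\edim}{edim}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title{Hyperbolic lattices and ergodic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \textit{ergodic dimension} of a countable group is the least dimension of an invariant random contractible complex on the group. We prove that every lattice in $\SU(n,1)$ has ergodic dimension exactly $n$, which is half the real dimension of the symmetric space. For lattices in $\SO(n,1)$, we show that it is $n/2+O((n\log n)^{2/3})$. The previous upper bounds were $2n-1$ and $n-1$. We also obtain finite covers of arithmetic hyperbolic manifolds of simplest type whose homology is sublinear, over every field, outside a window of $o(n)$ degrees.
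\end{abstract}

\maketitle

\section{Introduction}

Randomness can lower the dimension of a group. The fundamental group of a closed hyperbolic surface does not act freely on a tree, but its elements can be joined into a random tree whose law is invariant under translations. Groups with this property are called \textit{treeable}. They are central to the theories of cost and orbit equivalence, and treeability is also one of the main routes to soficity.

Gaboriau~\cite{Ga} extended this notion to all dimensions. The \textit{ergodic dimension} $\edim\Gamma$ of a countable group $\Gamma$ is the least $d$ for which there is a contractible $d$-dimensional random simplicial complex, with vertices in $\Gamma\times\mathbb N$, whose law is $\Gamma$-invariant. It is an invariant of measure equivalence, so all lattices in a given Lie group have the same ergodic dimension. It is at most the geometric dimension of $\Gamma$, and at least the degree of any non-zero $\ell^2$-Betti number.

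For the closest relatives of surface groups, these bounds are far apart. The fundamental group of a closed real or complex hyperbolic manifold of real dimension $d$ has geometric dimension $d$, while its $\ell^2$-Betti numbers vanish outside degree $d/2$. To our knowledge, the best available upper bound on its ergodic dimension is $d-1$, and the following problem has been open whenever $d\geq4$.

\begin{problem}\label{prob}
What is the ergodic dimension of a real or complex hyperbolic lattice?
\end{problem}

We solve this problem in the complex case, and we solve it asymptotically in the real case.

\begin{theorem}\label{thm:complex}
For every $n\geq1$, every lattice in $\SU(n,1)$ has ergodic dimension $n$.
\end{theorem}

The upper bound holds for the fundamental group of any compact aspherical complex $n$-fold with a finite holomorphic map to a complex torus (Theorem~\ref{thm:torus}).

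\begin{theorem}\label{thm:real}
There is an absolute constant $C$ such that, for all $n\geq2$ and every lattice $\Gamma$ in $\SO(n,1)$,
\[\lfloor n/2\rfloor\leq\edim\Gamma\leq n/2+C(n\log n)^{2/3}\,.\]
\end{theorem}

\noindent\textit{Remark.} Theorem~\ref{thm:real} does not give the exact value, and it improves on $n-1$ only for large $n$. Both theorems concern suitably chosen actions of the lattice. We make no claim about Bernoulli shifts.

\subsection{Previous work}
The lower bounds in both theorems follow from the work of Gaboriau~\cite{Ga} and Borel~\cite{Bo}. For odd $n$, an argument of Gaboriau and No\^us~\cite{GN} raises the one in Theorem~\ref{thm:real} to $\lceil n/2\rceil$. In the other direction, Conley, Gaboriau, Marks and Tucker-Drob~\cite{CGMT} proved that the fundamental group of a closed aspherical $d$-manifold, $d\geq2$, has ergodic dimension at most $d-1$. They remove the top-dimensional cells along a one-ended forest in the dual graph, and their bound holds for all free measure-preserving actions. It is sharp for hyperbolic surfaces and hyperbolic $3$-manifolds.

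Sol\'e-Pi~\cite{SP} used a reduction of dimension to prove that one-ended, minor-excluded unimodular graphs are sofic (see Ishikura~\cite{Is} for arbitrary planar graphs). Starting from a Voronoi partition, he builds sparse invariant sets, called \textit{filaments}, whose removal leaves a graph of bounded treewidth. He then sends their density to zero. He suggests that such a procedure might lower the dimension of other complexes, but does not consider Problem~\ref{prob}.

On the complex side, the closest work is that of Llosa Isenrich and Py~\cite{LP}. They combine finite Albanese maps with Morse theory to find subgroups of complex hyperbolic lattices with exotic finiteness properties.

\subsection{Homology of finite covers}
By L\"uck's approximation theorem~\cite{Lu}, a closed hyperbolic $n$-manifold has finite covers whose rational Betti numbers outside degree $n/2$ are negligible compared with the degree of the cover. Much less is known in positive characteristic. Fibering theorems cover degree one~\cite{Ki} and some examples of low dimension~\cite{IMM}, and~\cite{ABFG} treats low degrees for many lattices of higher rank. Moreover, closed aspherical manifolds with word-hyperbolic fundamental group can have linear growth of mod $p$ homology outside the middle degree~\cite{AOS}. The proof of Theorem~\ref{thm:real} yields the following result. Manifolds of simplest type are defined in Section~\ref{sub:arith}.

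\begin{theorem}\label{thm:covers}
There is an absolute constant $C$ with the following property. Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, and let $\varepsilon>0$. Then $M$ has a connected finite cover $M'$ such that
\[\dim H_i(M';\mathbb F)\leq\varepsilon\deg(M'\to M)\]
for every field $\mathbb F$ and every $i$ with $|i-n/2|\geq C(n\log n)^{2/3}$.
\end{theorem}

\subsection{About our proofs}
We take our plan from~\cite{SP}: delete a sparse invariant set, show that what is left has smaller dimension, and let the deleted set disappear. To lose half of the dimensions, we need filaments of codimension one. We map the symmetric space to a Euclidean space, take the Voronoi partition of a very sparse random lattice there, and pull back its walls. The map is chosen so that the Hessians of its linear projections have roughly as many positive eigenvalues as negative ones.

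In the complex case the map is holomorphic, and this balance is exact. The Morse theory goes back to Andreotti, Frankel and Narasimhan~\cite{AF,AN}. The use of Runge's theorem along nested random boxes comes from Weiss's construction of measurable entire functions~\cite{We}.

In the real case the map is a Gaussian field, built from a kernel of Faraut and Harzallah~\cite{FH}. We climb it by small orthogonal steps along top eigenvectors of the Hessian, as in Subag's algorithm for spherical spin glasses~\cite{Su}, but we move a whole skeleton at once. Pushing a skeleton along a height function is the basic operation in the work of Bieri and Renz~\cite{BR}. Ding, Gwynne and Zhuang~\cite{DGZ} found a related high-dimensional phenomenon for paths of thick points.

\subsection{Subsequent work}
We expect that the error term in Theorem~\ref{thm:real} is unnecessary.

\begin{conjecture}
Every lattice in $\SO(n,1)$ has ergodic dimension $\lceil n/2\rceil$.
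\end{conjecture}

The quaternionic case is also left open. There, property (T) rules out the maps to Euclidean space that we use.

\section{Proof overview}

\subsection{The complex case}
A suitable complex hyperbolic $n$-fold has an abelian cover $Y$ which immerses properly and holomorphically in some $\CC^q$. Remove from $Y$ the preimage of the walls of a random grid of mesh $2^k$. The remaining pieces are Stein manifolds, so they are built from cells of dimension at most $n$. Passing to a coarser grid means putting some walls back, and one would expect this to require cells of dimension $n+1$. Runge's theorem shows that it does not. The union over $k$ is then an $n$-dimensional model of $Y$.

\subsection{The real case}
We use a Gaussian field $h:\HH^n\to\R^n$ whose increments have an isometry-invariant law. The Hessian of each coordinate is a Gaussian symmetric matrix. Large deviations of its middle eigenvalues are so unlikely that we can take a union bound over all outward paths. As a result, for some $j=n/2-o(n)$, the $j$-skeleton of a triangulation can be pushed properly to infinity by increasing a linear projection of $h$ along each trajectory. By Poincar\'e duality, this contracts the dual chain complex in degrees at least $n-j$.

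The contraction depends on a choice of origin in $\R^n$, which breaks the invariance. We therefore place origins on a sparse random lattice, and let each cell use the one nearest to its image. The result is invariant, and it is a contraction away from the filaments. A mapping telescope turns a sequence of these approximate contractions into a contractible complex of dimension $n-j$.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} lists the results that we quote, and Section~\ref{sec:complex} proves Theorem~\ref{thm:complex}. The Gaussian field is studied in Section~\ref{sec:field} and used to move the skeleton in Section~\ref{sec:push}. The filaments appear in Section~\ref{sec:filaments}. Theorems~\ref{thm:real} and~\ref{thm:covers} are proved in Sections~\ref{sec:limits} and~\ref{sec:covers}.

\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ stand for positive absolute constants, which may change from line to line. Chains have integer coefficients unless we say otherwise.

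\subsection{Ergodic dimension}
Our complexes need not be locally finite, and any countable free $\Gamma$-set may replace $\Gamma\times\mathbb N$. In~\cite{Ga}, ergodic dimension is defined using complexes over the orbit relations of free measure-preserving actions. The two definitions agree, since any action becomes free after taking its product with a Bernoulli shift. Clearly, ergodic dimension does not increase when passing to a subgroup. We also use the following facts.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Ergodic dimension is invariant under measure equivalence, and the $\ell^2$-Betti numbers of $\Gamma$ vanish in degrees above $\edim\Gamma$~\cite{Ga}.
\item\label{E2} The $m$-th $\ell^2$-Betti number of a cocompact lattice in $\SU(m,1)$ or $\SO(2m,1)$ is positive~\cite{Bo}.
\end{enumerate}
These give the lower bounds in Theorems~\ref{thm:complex} and~\ref{thm:real}. For odd $n$, one uses the inclusion $\SO(n-1,1;\Z)\subset\SO(n,1;\Z)$.

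\subsection{Arithmetic lattices}\label{sub:arith}
We view complex hyperbolic space as the unit ball of $\CC^n$, on which $\SU(n,1)$ acts projectively. Its real points form the Klein model of $\HH^n$, in which
\[\cosh d(x,y)=\frac{1-x\cdot y}{\sqrt{(1-|x|^2)(1-|y|^2)}}\,.\]
Every isometry of $\HH^n$ extends holomorphically to the complex ball.

Let $F\neq\mathbb Q$ be a totally real number field. Consider a quadratic form over $F$ which has signature $(n,1)$ at one real place and is definite at the others. Its integral special orthogonal group is a cocompact lattice in $\SO(n,1)$. A closed hyperbolic manifold is \textit{of simplest type} if its group is commensurable with such a lattice. Regarding the form as Hermitian over $F(\sqrt{-1})$ embeds this lattice in a cocompact arithmetic lattice of $\SU(n,1)$. The latter has a torsion-free subgroup $\Delta$ of finite index with the following properties.
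\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} There is a non-zero $\Delta$-invariant holomorphic $1$-form $\omega$ on the complex ball (Kazhdan~\cite{Ka}; see~\cite[Chapter VIII]{BW}).
\item\label{A2} The commensurator of $\Delta$ is dense in $\SU(n,1)$. The Haar probability measure on $\Delta\backslash\SU(n,1)$ is a weak limit of uniform measures on finite sets $\Delta\backslash\Delta\gamma\Delta$, with $\gamma$ in the commensurator~\cite{EO}.
\end{enumerate}

\subsection{Gaussian estimates}
The eigenvalues of a symmetric matrix are denoted by $\lambda_1\geq\dots\geq\lambda_n$. By the Hoffman--Wielandt inequality, the vector of eigenvalues is a $1$-Lipschitz function for the Hilbert--Schmidt norm. A \textit{GOE matrix} is a matrix $(G+G^{\mathsf T})/\sqrt2$, where $G$ has independent standard Gaussian entries. Its covariance operator has norm $2$.
\begin{enumerate}[label=(G\arabic*)]
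\item\label{G1} Let $Z$ be an $L$-Lipschitz function of a Gaussian vector whose covariance operator has norm at most $\sigma^2$. Then $\operatorname{Var}Z\leq\sigma^2L^2$ and $\PP[|Z-\E Z|\geq t]\leq2e^{-t^2/(2\sigma^2L^2)}$. The same holds, with $L=1$, if $Z$ is the supremum of a continuous centered Gaussian process on a compact metric space, with variances at most $\sigma^2$~\cite{Le}.
\item\label{G2} The expected number of eigenvalues of an $n\times n$ GOE matrix in an interval $I$ is at most $C\sqrt n\,|I|$~\cite{APSSS}.
\end{enumerate}

\section{Cutting complex manifolds along sparse walls}\label{sec:complex}

In this section we prove the following statement and deduce Theorem~\ref{thm:complex} from it.

\begin{theorem}\label{thm:torus}
Let $M$ be a compact, connected, aspherical complex manifold of complex dimension $n$. If $M$ admits a holomorphic map with finite fibers to a compact complex torus, then $\edim\pi_1(M)\leq n$.
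\end{theorem}

Write the torus as $\CC^q/\Lambda$, and choose real linear coordinates $x_1,\dots,x_{2q}$ in which $\Lambda=\Z^{2q}$. Let $Y\to M$ be the pullback of the covering $\CC^q\to\CC^q/\Lambda$. We write the action of $\Lambda$ on $Y$ additively. The induced map $f:Y\to\CC^q$ is equivariant, proper and finite, so $Y$ is Stein~\cite{GR}. In particular, $Y$ carries a smooth strictly plurisubharmonic (psh) function $\theta\geq0$. If $f$ is an immersion, one can simply take $\theta=|f|^2$.

Set $V_k:=f^{-1}\big((0,2^k)^{2q}\big)$. For $W\subseteq V_k$, let $W^+\subseteq V_{k+1}$ be the union of the disjoint translates $\nu+W$, where $\nu\in\{0,2^k\}^{2q}$. Thus, $V_k^+$ is obtained from $V_{k+1}$ by removing the walls $\{x_i\circ f=2^k\}$.

\begin{lemma}\label{lem:runge}
There are compact sets $W_k\subset V_k$, with $W_0=\emptyset$, such that for every $k$:
\begin{enumerate}[label=(\roman*)]
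\item $W_k$ contains $f^{-1}\big([1,2^k-1]^{2q}\big)$;
\item $W_{k+1}$ contains $W_k^+$ and, up to homotopy equivalence relative to $W_k^+$, is obtained from it by attaching finitely many cells of dimension at most $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $W_k$ inductively as $\{\varphi_k\leq0\}$, where $\varphi_k$ is a smooth strictly psh exhaustion function of $V_k$ having $0$ as a regular value. Let $\beta_k\geq0$ be a smooth convex exhaustion function of $(0,2^k)^{2q}$, and start with $\varphi_0:=1+\theta+\beta_0\circ f$.

Given $\varphi_k$, extend it by translations to a function $\varphi$ on $V_k^+$. Let $\xi_i$ be the complex linear form with real part $x_i$. The set $\xi_i(f(W_k^+))$ lies in two closed rectangles, one strictly on each side of the line $\{\operatorname{Re}=2^k\}$. The image under $\xi_i\circ f$ of the $i$-th wall of $V_{k+1}$ lies in a compact segment of this line. By Runge's theorem, there is a polynomial $p_i$ with $|p_i|^2<1/(4q)$ on the rectangles and $|p_i|>2$ on the segment. For small $\delta>0$, the function
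\[\psi:=\sum_{i=1}^{2q}|p_i\circ\xi_i\circ f|^2+\delta(\theta+\beta_{k+1}\circ f)-1\]
is a strictly psh exhaustion function of $V_{k+1}$ which is negative on $W_k^+$. It exceeds $3$ on the walls, so $\{\psi\leq2\}$ is a compact subset of $V_k^+$.

Choose $A>0$ so large that $A\psi<\varphi-1$ on $W_k^+$ and $A\psi>\varphi+1$ on $\{1\leq\psi\leq2\}$. Let $\widetilde\max(s,t):=(s+t+\chi(s-t))/2$, where $\chi$ is smooth and convex, and $\chi(r)=|r|$ for $|r|\geq1$. This operation dominates the maximum and preserves strict plurisubharmonicity. Define
\[\varphi':=\widetilde\max(\varphi,A\psi)\ \text{ on }\{\psi<2\}\,,\qquad\varphi':=A\psi\ \text{ on }\{\psi>1\}\,.\]
The two definitions agree on the overlap. Hence $\varphi'$ is a smooth strictly psh exhaustion function of $V_{k+1}$. It equals $\varphi$ near $W_k^+$ and is positive outside $W_k^+$.

Take a regular value $r>0$ so large that $W_{k+1}:=\{\varphi'\leq r\}$ satisfies (i). After a $C^2$-small perturbation, compactly supported in $\{0<\varphi'<r\}$, all critical points in this region are non-degenerate. The Hessian $Q$ at such a point satisfies $Q(v,v)+Q(iv,iv)>0$ for $v\neq0$. A subspace on which $Q$ is negative definite therefore contains no complex line, so the index is at most $n$. Morse theory gives (ii), and we set $\varphi_{k+1}:=\varphi'-r$.
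\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
By (ii), there are finite simplicial complexes $L_k$ of dimension at most $n$ and homotopy equivalences $e_k:L_k\to W_k$ with the following compatibility. The complex $L_{k+1}$ contains the disjoint union $L_k^+$ of copies $\nu+L_k$, $\nu\in\{0,2^k\}^{2q}$, and $e_{k+1}$ restricts to $\nu+e_k$ on each of them. Indeed, we can transfer the cells one at a time, replacing each by the simplicial mapping cone of a simplicial approximation to its attaching map.

Let $\tau$ be a Haar-random element of $\varprojlim\Lambda/2^k\Lambda$, and set
\[W_k(\tau):=\bigsqcup_{\nu\equiv\tau\ (2^k)}(\nu+W_k)\,,\qquad L_k(\tau):=\bigsqcup_{\nu\equiv\tau\ (2^k)}(\nu+L_k)\,.\]
Both sequences increase with $k$. The homotopy equivalences $L_k(\tau)\to W_k(\tau)$ combine into a map $e$ from $L(\tau):=\bigcup_kL_k(\tau)$ to $Y$. By (i), a fixed compact subset of $Y$ lies in $W_k(\tau)$ with probability tending to $1$. Thus, a.s.\ every compact subset lies in some $W_k(\tau)$, and so $e$ is a weak homotopy equivalence.

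Let $\Gamma:=\pi_1(M)$. The universal cover $\widetilde M$ covers a component of $Y$, equivariantly with respect to the induced homomorphism $\Gamma\to\Lambda$. Let $\Sigma(\tau)$ be the pullback of this covering along $e$. It is a simplicial complex of dimension at most $n$. It is a.s.\ weakly equivalent to $\widetilde M$, and hence contractible.

Every vertex of $L(\tau)$ can be written uniquely as $\nu+v$, with $v$ a vertex of some $L_k$ outside $L_{k-1}^+$. A vertex of $\Sigma(\tau)$ above it is determined by $(k,v)$ and a point of $\widetilde M$ lying over the image of $e_k(v)$ in $M$. These labels range over a fixed countable free $\Gamma$-set. With this labeling, $\tau\mapsto\Sigma(\tau)$ is measurable and $\Gamma$-equivariant. Since translations preserve the law of $\tau$, the law of $\Sigma(\tau)$ is invariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By~\ref{E1} and Theorem~\ref{thm:torus}, it suffices to find one compact quotient of the ball whose Albanese map is an immersion. The existence of such quotients is known (see~\cite{LP}), and we recall the argument.

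Take $\Delta$ and $\omega$ as in~\ref{A1}. The group $\SU(n,1)$ is transitive on unit tangent vectors, and the commensurator of $\Delta$ is dense. So, for each unit vector, some translate of $\omega$ by the commensurator does not vanish on it. By compactness, finitely many translates suffice for all unit vectors over a compact fundamental domain of $\Delta$. Their $\Delta$-orbits form a finite family of forms with no common kernel at any point. The whole family descends to the quotient by a subgroup of finite index, whose Albanese map is then an immersion.
\end{proof}

\section{A Gaussian field on hyperbolic space}\label{sec:field}

From now on, $n$ is larger than a suitable absolute constant. The remaining cases of Theorems~\ref{thm:real} and~\ref{thm:covers} are absorbed by increasing $C$. For a large absolute constant $C_0$, define
\[w:=\lceil C_0(n\log n)^{2/3}\rceil\,,\qquad j:=\lfloor n/2\rfloor-2w-2\,,\qquad T:=n^2\,,\]
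and let $\ell>0$ satisfy $\cosh\ell=e^{1/T}$. Then $\sqrt2/n\leq\ell\leq2/n$.

Let $h=(h_1,\dots,h_n)$ consist of independent copies of the series
\[h_1(x):=\sum_{p\geq1}\frac1{\sqrt p}\sum_{i_1,\dots,i_p}G_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p}\,,\]
whose coefficients are independent real standard Gaussians. The $p$-th term has second moment $|x|^{2p}/p$. Hence, the series a.s.\ converges to a holomorphic function on the complex unit ball, and
\begin{equation}\label{eq:cov}
\E\big[h_1(x)\overline{h_1(y)}\big]=-\log(1-x\cdot\bar y)\,.
\end{equation}
For $x,y\in\HH^n$, this gives $\E(h_1(x)-h_1(y))^2=2\log\cosh d(x,y)$. Therefore $h\circ\gamma-h(\gamma0)$ has the same law as $h$, for every isometry $\gamma$ of $\HH^n$. By analytic continuation, this remains true on the complex ball. For $a\in\R^n$ we write $h_a:=a\cdot h$, which is distributed as $h_1$ when $|a|=1$.

Fix maximal $\ell$-separated subsets $\mathcal N$ of $\HH^n$ and $\mathcal A$ of the unit sphere of $\R^n$. For each $z\in\mathcal N$, choose an isometry $\gamma_z$ with $\gamma_z0=z$, and put
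\[h^z:=h\circ\gamma_z-h(z)\,,\qquad N(z):=\sup\{|h^z(\zeta)|:\zeta\in\CC^n,\ |\zeta|\leq1/2\}\,.\]
The Christoffel symbols of the Klein model are given by $(u,v)\mapsto((x\cdot u)v+(x\cdot v)u)/(1-|x|^2)$, and they vanish at the origin. So, for $|a|=1$, the covariant Hessian $\nabla^2h_a(z)$ is the Euclidean Hessian of $h_a^z$ at $0$, which is a GOE matrix. The same formula and Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
\|\nabla^ih_a(y)\|\leq C|a|N(z)\qquad\text{for }i=2,3\text{ and }d(y,z)\leq1/4\,.
\end{equation}
Here we use the operator norms of multilinear forms, so that $C$ does not depend on $n$.

Call a sequence $z_0,\dots,z_{m-1}$ in $\mathcal N$ \textit{admissible} if $d(z_i,z_{i+1})\leq3\log n$ and $d(z_i,z_{i'})\geq|i-i'|-2$ for all indices. The aim of this section is to control $h$ along all such sequences at once.

\begin{theorem}\label{thm:field}
If $C_0$ is large enough, then a.s.\ the following holds for every bounded set $B\subset\HH^n$ and all sufficiently large $m$. For each admissible sequence $z_0,\dots,z_{m-1}$ with $z_{m-1}\in B$, and each $a\in\mathcal A$,
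\[\sum_{i<m}\lambda_{j+3}\big(\nabla^2h_a(z_i)\big)\geq mn^{1/6}\qquad\text{and}\qquad\sum_{i<m}N(z_i)\leq mn\,.\]
\end{theorem}

The Lipschitz constant of a single eigenvalue is too large for our union bound, so we work with an average:
\[\Phi:=\frac1w\big(\lambda_{j+3}+\dots+\lambda_{j+w+2}\big)\leq\lambda_{j+3}\,.\]
This function is $w^{-1/2}$-Lipschitz for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:means}
For a GOE matrix, $\E\Phi\geq cw/\sqrt n$. Also, $\E N(z)\leq C\sqrt n$ for all $z\in\mathcal N$.
\end{lemma}

\begin{proof}
Let $i:=j+w+2=\lfloor n/2\rfloor-w$ and $\mu:=\E\lambda_i\leq\E\Phi$. By symmetry, $\E\lambda_{n+1-i}=-\mu\leq0$. Each eigenvalue has variance at most $2$, by~\ref{G1}. So, with probability at least $1/2$, the interval $[-\mu-3,\mu+3]$ contains all of $\lambda_i,\dots,\lambda_{n+1-i}$, which are at least $2w$ eigenvalues. Now~\ref{G2} gives $w\leq C\sqrt n(2\mu+6)$. The first bound follows, as $w/\sqrt n\to\infty$.

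For the second bound, regard the Gaussian coefficients of degree $p$ of $h$ as a $(p+1)$-linear form $G_p$ on $\R^n$. Its norm is at most twice its maximum over a product of $1/(2p+2)$-nets of the sphere. This product can be taken to have at most $(6p+6)^{n(p+1)}$ elements, so $\E\|G_p\|\leq Cp\sqrt n$. Splitting $\zeta$ into its real and imaginary parts gives $|h(\zeta)|\leq\sum_p2^{-p/2}\|G_p\|$ whenever $|\zeta|\leq1/2$. It remains to take expectations.
\end{proof}

\begin{lemma}\label{lem:decay}
For $z,z'\in\mathcal N$ and $\zeta,\zeta'\in\CC^n$ of norm at most $1/2$, we have
\[\big|\E\big[h_1^z(\zeta)\overline{h_1^{z'}(\zeta')}\big]\big|\leq2e^{-d(z,z')}\,.\]
\end{lemma}

\begin{proof}
Put $\gamma:=\gamma_z^{-1}\gamma_{z'}$ and $d:=d(z,z')$. By invariance and~\eqref{eq:cov}, the expectation is the difference between the values of $y\mapsto-\log(1-\zeta\cdot\bar y)$ at $\gamma\zeta'$ and at $\gamma0$. This function is $1$-Lipschitz on the unit ball for the Euclidean metric. Up to rotations, $\gamma$ is a translation along the first axis. Writing $t:=\tanh d$, we then have
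\[\gamma\zeta'-\gamma0=\frac{\sqrt{1-t^2}}{1+t\zeta_1'}\big(\sqrt{1-t^2}\,\zeta_1',\zeta_2',\dots,\zeta_n'\big)\,.\]
The norm of this vector is at most $1/\cosh d\leq2e^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Fix an admissible sequence and some $a\in\mathcal A$. By Lemma~\ref{lem:decay} and Cauchy's estimates, the covariance between an entry of $\nabla^2h_a(z_i)$ and an entry of $\nabla^2h_a(z_{i'})$ has absolute value at most $Ce^{-|i-i'|}$. Thus, the $(i,i')$ block of the covariance operator of $(\nabla^2h_a(z_i))_{i<m}$ has norm at most $\min\{2,Cn^2e^{-|i-i'|}\}$. Summing over $i'$, we see that the whole operator has norm at most $C\log n$.

The sum $S:=\sum_i\Phi(\nabla^2h_a(z_i))$ is a $\sqrt{m/w}$-Lipschitz function of these Hessians. By Lemma~\ref{lem:means}, $\E S\geq cmw/\sqrt n\geq2mn^{1/6}$. Hence,~\ref{G1} yields
\begin{equation}\label{eq:tail1}
\PP[S<mn^{1/6}]\leq2\exp\Big(-\frac{cmw^3}{n\log n}\Big)\leq2\exp(-cC_0^3mn\log n)\,.
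\end{equation}

Next, $\sum_iN(z_i)$ is the supremum of $\sum_i\operatorname{Re}\langle h^{z_i}(\zeta_i),v_i\rangle$ over $|\zeta_i|\leq1/2$ and unit vectors $v_i\in\CC^n$. By Lemma~\ref{lem:decay} and the independence of the coordinates of $h$, each of these variables has variance at most $Cm$. Lemma~\ref{lem:means} and~\ref{G1} give
\begin{equation}\label{eq:tail2}
\PP\Big[\sum_iN(z_i)>mn\Big]\leq2\exp(-cmn^2)\,.
\end{equation}

By comparing volumes, both $|\mathcal A|$ and the number of points of $\mathcal N$ in a ball of radius $3\log n$ are at most $e^{Cn\log n}$. So there are at most $|\mathcal N\cap B|\,e^{Cmn\log n}$ choices of $a$ and of an admissible sequence of length $m$ ending in $B$. If $C_0$ is large, the product of this number with~\eqref{eq:tail1} or~\eqref{eq:tail2} is summable in $m$. We conclude by applying the Borel--Cantelli lemma to a sequence of balls exhausting $\HH^n$.
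\end{proof}

\section{Pushing a skeleton to infinity}\label{sec:push}

Let $M=\Gamma\backslash\HH^n$ be a closed oriented hyperbolic manifold. Lift a smooth triangulation of $M$ to a triangulation $X$ of $\HH^n$, and let $K$ be the $j$-skeleton of $X$. Fix $\Gamma$-invariant smooth vector fields $\eta_1,\dots,\eta_r$ which span every tangent space. Let $b=(b_t)_{t\geq0}$ be a sequence of independent standard Gaussian vectors in $\R^r$, independent of $h$. We let $\Gamma$ act trivially on $b$.

\begin{theorem}\label{thm:push}
There is a measurable, $\Gamma$-equivariant, partially defined rule which takes $b$ and a smooth function $g:\HH^n\to\R^n$ and returns continuous maps $F_0,F_1,\ldots:K\to\HH^n$, with the following property. Suppose that $g=h+U$, where $U\in\R^n$ has a density and is independent of $(h,b)$. Then a.s.\ the rule is defined, $F_0$ is the inclusion, and:
\begin{enumerate}[label=(\Roman*)]
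\item $d(F_m(x),F_{m+1}(x))\leq2n$ for all $m$ and $x$;
\item each bounded subset of $\HH^n$ meets $F_m(K)$ for only finitely many $m$.
\end{enumerate}
\end{theorem}

To choose directions continuously on $K$, we use a general position argument.

\begin{lemma}\label{lem:generic}
Let $A(x)$ be a matrix with $r$ columns and rank at least $j+1$, which is a locally Lipschitz function of $x\in K$. Then almost every $v\in\R^r$ satisfies $A(x)v\neq0$ for all $x\in K$.
\end{lemma}

\begin{proof}
Cover $K$ by countably many open sets, on each of which a fixed $(j+1)\times(j+1)$ submatrix is invertible. On such a set, the equation $A(x)v=0$ expresses $j+1$ coordinates of $v$ as locally Lipschitz functions of $x$ and the other $r-j-1$ coordinates. The solutions $v$ thus lie in a locally Lipschitz image of a set of dimension $r-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:push}]
Since $h(K)$ has measure zero in $\R^n$, a.s.\ $g$ does not vanish on $K$. Let $a(x):=g(x)/|g(x)|$. We construct locally Lipschitz maps $y_t:K\to\HH^n$, starting from $y_0(x)=x$, such that
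\[d(x,y_t(x))=\rho_t\,,\qquad\text{where }\cosh\rho_t=e^{t/T}\,.\]

Suppose that $y_t$ is given. Fix $x$, and write $a=a(x)$, $y_t=y_t(x)$ and $g_a=a\cdot g$. Let $E$ be the hyperplane in the tangent space at $y_t$ which is orthogonal to the geodesic from $x$. For $t=0$, let $E$ be the whole tangent space. On $E$, consider the symmetric operators
\[Q:=\big(\nabla^2g_a-\ell^{-2}\,dg_a\otimes dg_a\big)\big|_E\,,\qquad P:=\big(Q-\lambda_{j+1}(Q)+1\big)_+\,,\]
where the subscript denotes the positive part. Extend $P$ by zero on $E^\perp$. It has rank at least $j+1$ and is a locally Lipschitz function of $x$. As $b_t$ has not been used yet, Lemma~\ref{lem:generic} shows that a.s.\ the vector $P\sum_ib_{t,i}\eta_i(y_t)$ is non-zero for all $x$. Normalize it to a unit vector $v\in E$, and set
\[y_{t+1}(x):=\exp_{y_t}(\ell v)\,.\]
The hyperbolic Pythagorean theorem gives $\cosh d(x,y_{t+1})=\cosh\rho_t\cosh\ell$, as required.

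Define $F_m:=y_{mT}$. This rule is measurable and equivariant, and (I) holds because $T\ell\leq2n$. To prove (II), we fix $x$ and examine its trajectory. Note that $g_a$ and $h_a$ differ by a constant.

\begin{claim}\label{claim:gain}
If $z\in\mathcal N$ and $a'\in\mathcal A$ satisfy $d(z,y_t)\leq\ell$ and $|a-a'|\leq\ell$, then
\[g_a(y_{t+1})-g_a(y_t)\geq\frac{\ell^2}2\Big(\lambda_{j+3}\big(\nabla^2h_{a'}(z)\big)-2-C\ell N(z)\Big)\,.\]
\end{claim}

\begin{proof}
Write $\lambda:=\lambda_{j+3}(\nabla^2h_a(y_t))$. The form $Q$ agrees with the Hessian on $E\cap\ker dg_a$, which has codimension at most $2$. So $\lambda_{j+1}(Q)\geq\lambda$, by the min-max principle. Since $v$ is in the range of $P$, we get $Q(v,v)\geq\lambda-1$. Setting $u:=dg_a(v)$, it follows that
\[\ell u+\frac{\ell^2}2\nabla^2g_a(v,v)\geq\ell u+\frac{u^2}2+\frac{\ell^2}2(\lambda-1)\geq\frac{\ell^2}2(\lambda-2)\,.\]
By~\eqref{eq:cauchy}, the remainder in Taylor's formula along the step is at most $C\ell^3N(z)$. By~\eqref{eq:cauchy} and parallel transport, replacing $(y_t,a)$ with $(z,a')$ changes $\lambda$ by at most $C\ell N(z)$.
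\end{proof}

Divide time into the blocks $[iT,(i+1)T)$. In the $i$-th block, choose a time $t_i$ at which $g_a(y_{t+1})-g_a(y_t)$ is smallest, and then a point $z_i\in\mathcal N$ within distance $\ell$ of $y_{t_i}$.

\begin{claim}\label{claim:admissible}
For every $m$, the sequence $z_0,\dots,z_{m-1}$ is admissible.
\end{claim}

\begin{proof}
We have $i\leq\rho_{t_i}\leq i+1+\log2$, which gives $d(z_i,z_{i'})\geq|i-i'|-2$. Now let $s:=t_i$ and $t:=t_{i+1}$, so that $0\leq\rho_t-\rho_s\leq3$. If $\rho_s<1$, then $d(y_s,y_t)\leq5$. Suppose that $\rho_s\geq1$. The trajectory from $y_s$ to $y_t$ has length at most $4n$ and stays at distance at least $\rho_s$ from $x$. The angle $\vartheta$ between these two points, seen from $x$, is therefore at most $4n/\sinh\rho_s$. By the law of cosines,
\[\cosh d(y_s,y_t)=\cosh(\rho_t-\rho_s)+\sinh\rho_s\sinh\rho_t\,(1-\cos\vartheta)\leq Cn^2\,.\]
In both cases, $d(z_i,z_{i+1})\leq2\log n+C\leq3\log n$.
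\end{proof}

Finally, let $B$ be bounded, and suppose that $F_m(x)\in B$. Then $z_{m-1}$ lies within distance $2n+1$ of $B$. Once $m$ exceeds a threshold which does not depend on $x$, Theorem~\ref{thm:field} and the two claims give
\[g_a(F_m(x))-g_a(x)\geq\frac{T\ell^2}2\,m\,\big(n^{1/6}-2-C\ell n\big)\geq m\,.\]
As $g_a(x)=|g(x)|\geq0$, this forces $m\leq\sup_B|g|$. Property (II) follows.
\end{proof}

\section{Voronoi cells and filaments}\label{sec:filaments}

Let $D$ be the cell decomposition of $\HH^n$ dual to $X$. Since $M$ is oriented, its chain complex $C_*(D)$ is equivariantly isomorphic to the complex $C_c^{n-*}(X)$ of finitely supported cochains.

For $R>0$, let $U$ be uniform in $[0,R)^n$ and independent of $(h,b)$. Consider the random map
\[\bar g_R:=(h+U)\bmod R\Z^n:\ \HH^n\to\R^n/R\Z^n\,.\]
Its law is $\Gamma$-invariant, because the increments of $h$ are invariant and $U$ absorbs the additive constant. We use it to contract the upper half of $C_*(D)$ away from a sparse set.

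\begin{theorem}\label{thm:filaments}
For every $\varepsilon>0$, there are some $R>0$ and random homomorphisms $s:C_i(D)\to C_{i+1}(D)$, for $i\geq n-j-1$, which are measurable $\Gamma$-equivariant functions of $(\bar g_R,b)$ and satisfy
\[\PP[\partial s\sigma+s\partial\sigma\neq\sigma]\leq\varepsilon\]
for every cell $\sigma$ of dimension at least $n-j$.
\end{theorem}

We first translate Theorem~\ref{thm:push} into the language of chains.

\begin{lemma}\label{lem:chains}
For $g$ as in Theorem~\ref{thm:push}, there is a measurable equivariant rule which a.s.\ produces from $(g,b)$ homomorphisms $s_g:C_i(D)\to C_{i+1}(D)$, for $i\geq n-j-1$, such that $\partial s_g+s_g\partial=\mathrm{id}$ in degrees at least $n-j$.
\end{lemma}

\begin{proof}
We begin by fixing a Borel, equivariant chain map $\alpha$ from the singular chains of $\HH^n$ to $C_*(X)$ which moves supports by a bounded distance. For this, apply the subdivision chain map of~\cite[Proposition 2.21]{Ha} to make all singular simplices uniformly small. Then replace each vertex of a small simplex by a vertex of $X$ at which its barycentric coordinate is largest, breaking ties by an ordering of the vertices of $M$. The vertices obtained in this way span a simplex of $X$, which counts as zero if there are repetitions.

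The same ordering gives an equivariant inclusion $\iota$ of $C_*(X)$ into the singular chains. As $C_*(X)$ is a free $\Z\Gamma$-resolution of $\Z$, there is an equivariant $p$ with $\alpha\iota-\mathrm{id}=\partial p+p\partial$.

Let $\Pi_m$ be the prism operator of the geodesic homotopy from $F_m$ to $F_{m+1}$, so that $\partial\Pi_m+\Pi_m\partial=(F_{m+1})_*-(F_m)_*$. On chains of degree at most $j$, define
\[H:=-p-\sum_{m\geq0}\alpha\Pi_m\iota\,.\]
By (I) and (II), a given simplex occurs in $\alpha\Pi_m\iota(\sigma)$ for only finitely many pairs $(m,\sigma)$. Hence $H$ is well defined with values in infinite chains, and its transpose preserves finite supports. The sum telescopes to $\partial H+H\partial=\mathrm{id}$ in degrees at most $j$. Take $s_g$ to be the transpose of $H$, under the identification of $C_c^{n-*}(X)$ with $C_*(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filaments}]
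The continuous lifts of $\bar g_R$ are the functions $h+U-\nu$ with $\nu\in R\Z^n$. A.s., Lemma~\ref{lem:chains} applies to all of them. Given a cell $e$ with barycenter $x_e$, let $g(e)$ be the unique lift whose value at $x_e$ lies in $[-R/2,R/2)^n$. In other words, $e$ uses the point $\nu$ whose Voronoi cell contains $h(x_e)+U$. Set
\[s(e):=s_{g(e)}(e)\,.\]
This is a measurable equivariant function of $(\bar g_R,b)$.

Say that a cell $\sigma$ \textit{belongs to a filament} if $g(e)\neq g(\sigma)$ for some facet $e$ of $\sigma$. If $\sigma$ has dimension at least $n-j$ and does not belong to a filament, then $\partial s\sigma+s\partial\sigma=\sigma$ by Lemma~\ref{lem:chains}. Since $U$ is uniform,
\[\PP[\sigma\text{ belongs to a filament}]\leq\frac1R\sum_{e\text{ facet of }\sigma}\E\|h(x_e)-h(x_\sigma)\|_1\,.\]
There are finitely many orbits of cells, so this is at most $\varepsilon$ for all $\sigma$ when $R$ is large.
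\end{proof}

\section{Taking limits}\label{sec:limits}

We now let the density of the filaments tend to zero.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
By~\ref{E1}, it is enough to treat the lattice $\Gamma$ of the last two sections. Put $k:=n-j-1\geq2$, and enumerate the $k$-cycles of $D$ as $c_1,c_2,\dots$. All of them are boundaries, since $D$ is contractible.

Take independent outputs $s_1,s_2,\dots$ of Theorem~\ref{thm:filaments}, with parameters $\varepsilon_1,\varepsilon_2,\dots$, and define
\[\phi_m:=\mathrm{id}-\partial s_m:\ C_k(D)\to C_k(D)\,.\]
Then $\partial\phi_m=\partial$. Also, for each $(k+1)$-cell $\sigma$, we have $\phi_m(\partial\sigma)=0$ with probability at least $1-\varepsilon_m$. We choose the parameters successively, so that
\begin{equation}\label{eq:kill}
\PP[\phi_m\phi_{m-1}\cdots\phi_l(c_i)\neq0]\leq2^{-m}\qquad\text{for all }i,l\leq m\,.
\end{equation}
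To see that this is possible, note that the laws of the cycles $\phi_{m-1}\cdots\phi_l(c_i)$ are already fixed when $\varepsilon_m$ is chosen. With probability at least $1-2^{-m-1}$, all of them bound chains supported on some deterministic finite set of cells. A union bound over this set gives~\eqref{eq:kill} for small $\varepsilon_m$. Consequently, a.s.\ for every $l$, every $k$-cycle is annihilated by $\phi_m\cdots\phi_l$ for some $m$.

Let $D'$ be obtained from the $(k-1)$-skeleton of $D$ by attaching a copy $(e,m)$ of each $k$-cell $e$ for every $m\geq0$. This is a $(k-1)$-connected regular cell complex. For each $k$-cell $e$ and each $m\geq1$, the chain
\[(e,m-1)-(\phi_m(e),m)\]
is a cycle of $D'$. By the Hurewicz theorem, it is represented by a map from a $k$-sphere. Attach a $(k+1)$-cell along each of these maps, and call the result $\Sigma$.

The complex $\Sigma$ is $(k-1)$-connected. Its boundary map on $(k+1)$-chains is injective, as one sees by looking at the smallest $m$ in a non-zero chain. Every $k$-cycle of $\Sigma$ is homologous to one of the form $(c_i,l-1)$. This in turn is homologous to $(\phi_m\cdots\phi_l(c_i),m)$, which a.s.\ vanishes for large $m$. So $\Sigma$ is a.s.\ simply connected and acyclic, and hence contractible.

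It remains to make $\Sigma$ simplicial in a measurable way. Subdivide $D'$ barycentrically. The possible triples $(e,m,\phi_m(e))$ form a countable free $\Gamma$-set. For each of them, fix in advance, equivariantly, a simplicial attaching map and its simplicial mapping cone. Then $\Sigma$ is a measurable equivariant function of $(s_m)_{m\geq1}$, with vertices in a fixed countable free $\Gamma$-set. We conclude that
\[\edim\Gamma\leq k+1=\lceil n/2\rceil+2w+2\,.\qedhere\]
\end{proof}

\section{Arithmeticity and finite covers}\label{sec:covers}

Suppose now that $M$ is of simplest type. For Theorem~\ref{thm:covers} we may pass to a finite cover, so we assume that $M$ is oriented and that $\Gamma$ is contained in the lattice $\Delta$ of Section~\ref{sub:arith}. We will approximate $\bar g_R$ by maps defined on finite covers of $M$.

Spaces of continuous maps carry the topology of locally uniform convergence. Call a law on such a space \textit{approximable} if it is a weak limit of finitely supported $\Gamma$-invariant laws. This property passes to mixtures, weak limits, independent products, and images under continuous equivariant maps.

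\begin{lemma}\label{lem:periodic}
For every $R>0$, the law of $\bar g_R$ is approximable.
\end{lemma}

\begin{proof}
We first show that the law of $h$, taken modulo additive constants, is approximable. Let $f$ be a primitive of the form $\omega$ in~\ref{A1}. Choose $\gamma\in\Delta\backslash\SU(n,1)$ according to Haar measure, and put $f_\gamma:=f\circ\gamma-f(\gamma0)$. The kernel
\[\mathcal K(x,y):=\E\big[f_\gamma(x)\overline{f_\gamma(y)}\big]\]
is holomorphic in $x$, antiholomorphic in $y$, and zero if $x=0$ or $y=0$. It is therefore determined by the form $i\partial\bar\partial\mathcal K(x,x)=\E[\gamma^*(i\omega\wedge\bar\omega)]$. This form is non-zero, non-negative and $\SU(n,1)$-invariant, so it is a positive multiple of $-i\partial\bar\partial\log(1-|x|^2)$. Thus, $\mathcal K$ is a positive multiple of the kernel~\eqref{eq:cov}.

Let $\vartheta$ be an independent uniform angle, and restrict $\operatorname{Re}(e^{i\vartheta}f_\gamma)$ to $\HH^n$. By~\ref{A2}, this random function is approximable modulo constants. It is centered, it has a deterministic Lipschitz constant, and its covariance is proportional to that of $h_1$. Normalized sums of independent copies have uniformly subgaussian increments, so they are tight. After rescaling, they converge in law to $h_1$ by the central limit theorem. Hence $h_1$, and so also $h$, is approximable modulo constants.

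Consider an atom $g:\HH^n\to\R^n$ of one of the approximating laws. It is fixed modulo constants by a subgroup $\Gamma'$ of finite index, and its periods $g(\gamma x)-g(x)$ define a class in $H^1(\Gamma';\R^n)$. By adding the primitive of an arbitrarily small closed form on $\Gamma'\backslash\HH^n$, we can make all periods lie in $R\mathbb Q^n$. Do this for one atom in each orbit, and average over $\Gamma/\Gamma'$ again. Now $(g+u)\bmod R\Z^n$ has a finite $\Gamma$-orbit for every $u\in\R^n$. Taking $u$ uniform in $[0,R)^n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Fix representatives of the orbits of cells of $D$. Call a cell $\sigma$ of dimension at least $n-j$ \textit{defective} if $\partial s\sigma+s\partial\sigma\neq\sigma$. By Theorem~\ref{thm:filaments}, we can make the expected number of defective representatives smaller than $\varepsilon$. By Fubini's theorem, this remains true for some fixed value of $b$. Then $s$ is an equivariant function of $\bar g_R$ alone.

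For each representative $e$, the chain $s(e)$ is a measurable function from a Polish space to a countable set. After a change on a set of arbitrarily small probability, it is defined everywhere and continuous at almost every value of $\bar g_R$. Make these changes and extend equivariantly, keeping the expectation below $\varepsilon$. The number of defective representatives is now a bounded, a.s.\ continuous function. By Lemma~\ref{lem:periodic}, its average over some finite $\Gamma$-orbit of maps is smaller than $\varepsilon$.

Let $\Gamma'$ be the stabilizer of a map in this orbit, and let $M':=\Gamma'\backslash\HH^n$. The corresponding $s$ descends to $M'$, where $\mathrm{id}-\partial s-s\partial$ vanishes on all but at most $\varepsilon[\Gamma:\Gamma']$ cells of dimension at least $n-j$. Over any field, and in each degree $i\geq n-j$, this operator has rank at most $\varepsilon[\Gamma:\Gamma']$ and sends each cycle to a homologous one. Therefore
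\[\dim H_i(M';\mathbb F)\leq\varepsilon[\Gamma:\Gamma']\qquad\text{for }i\geq n-j\,.\]
Poincar\'e duality gives the same bound for $i\leq j$, which completes the proof.
\end{proof}

\end{document}
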